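\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{{\mathscr L}}
\renewcommand{\div}{{\rm div}\,}
\newcommand{\divtx}{{\rm div}_{t,x}\,}
\newcommand{\loc}{{\rm loc}}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[$BV$ regularization and the Keyfitz and Kranzer system]
{A $BV$ regularizing effect in several space dimensions, and generic
well-posedness of the Keyfitz and Kranzer system}
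\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a residual set of $C^1$ fluxes, the Keyfitz and Kranzer
system is globally well-posed for all bounded initial data, in any space
dimension and with vacuum allowed. The main step is a multidimensional
counterpart of Ole{\u\i}nik's regularizing effect: after adding to any smooth
flux an arbitrarily small multiple of a fixed $C^{1,\alpha}$ function, all
bounded entropy solutions of the scalar conservation law are locally $BV$ at
positive times, with variation $O(1/t)$. In dimension $d\geq2$ no $C^2$ flux
has this property.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Keyfitz and Kranzer system with bounded data}

Very few hyperbolic systems in several space dimensions are known to be
globally solvable for large data. One of them is the Keyfitz and Kranzer
system \cite{KK}
\begin{equation}\label{e:kk}
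\partial_t U+\div\big(U\otimes f(|U|)\big)=0,\qquad U(0,\cdot)=\bar U,
\end{equation}
where $U:[0,+\infty[\times\R^d\to\R^p$. With $F(\rho):=\rho f(\rho)$, the
modulus $\rho=|U|$ formally solves
\begin{equation}\label{e:scl}
\partial_t\rho+\div F(\rho)=0,
\end{equation}
and then \eqref{e:kk} is a linear continuity equation with velocity
$f(\rho)$. Using Ambrosio's theorem on $BV$ vector fields \cite{Amb},
Ambrosio and De Lellis \cite{ADL} and Ambrosio, Bouchut and De Lellis
\cite{ABDL} proved well-posedness when $|\bar U|\in L^\infty\cap BV_\loc$.
See \cite{DL} for a survey and \cite{CCS} for boundary value problems.

The scalar equation is well-posed in $L^\infty$, and it is natural to ask
whether the system is too. For $d=1$ the answer is positive, by results of
Freist\"uhler \cite{Fre} and Panov \cite{Pan1}. For $d=2$, Bressan \cite{Bre}
found a Lipschitz flux for which the problem is ill-posed, and concluded that
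the data should be taken in a smaller space. Crippa and De Lellis \cite{CDL}
later ruled out a natural functional-analytic approach to data beyond $BV$.

Our starting point is the work of Ambrosio, Crippa, Figalli and Spinolo
\cite{ACFS}. They showed that the $BV$ norm of the velocity may blow up at
$t=0$ at any rate, if the transported density is strongly continuous and
locally bounded away from zero. The $L^\infty$ theory of \eqref{e:kk} is thus
essentially reduced to a regularizing effect from $L^\infty$ to $BV$ for
\eqref{e:scl}. Since such an effect was available only for $d=1$, their
applications, to \eqref{e:kk} and to the chromatography system, are
one-dimensional.

In this paper we remove the restriction on the dimension. We prove in
Theorem~\ref{t:kk} that \emph{for a residual set of fluxes $F\in C^1$, and for
any $d$ and $p$, every $\bar U\in L^\infty$ generates a unique renormalized
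entropy solution of \eqref{e:kk}, which depends continuously on $\bar U$.}
The set of fluxes does not depend on the datum, and it contains an explicit
dense family. Bressan's phenomenon is therefore exceptional in $C^1$ in the
sense of Baire category, although it occurs for a dense set of fluxes
(Proposition~\ref{p:bad}). We are not aware of an earlier well-posedness
theorem for \eqref{e:kk} covering all bounded data when the flux is nonlinear
in several independent directions.

\subsection{Regularizing effects for scalar conservation laws}

If $d=1$ and $F''\geq c>0$, bounded entropy solutions of \eqref{e:scl} have
local variation $O(1/t)$, by Ole{\u\i}nik's estimate \cite{Ole}. In several
dimensions the known substitutes are weaker. They include the one-sided bound
of Hoff \cite{Hof} for special fluxes, the fractional Sobolev estimates
obtained from the kinetic formulation of Lions, Perthame and Tadmor
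\cite{LPT} (see also \cite{TT,Jab,GL}), and the structure theorem of De
Lellis, Otto and Westdickenberg \cite{DOW}. In fact Ghoshal and Jana
\cite{GJ} proved that, if $d\geq2$, \emph{every} $C^2$ flux admits a bounded
entropy solution which is not locally $BV$ at positive times. The reason is
that some direction is always orthogonal to $F''(v)$, and small oscillations
around $v$ in that direction decay too slowly.

This obstruction requires second derivatives. We show in Theorem~\ref{t:bv}
that it disappears if one adds to $F$ a small lacunary series of periodic
ripples. For the perturbed flux, all bounded entropy solutions have local
variation $O(1/t)$, in any dimension. There is an analogy with regularization
by irregular functions of time \cite{CG,ChG}, but our flux is autonomous.

The idea of the proof is the following. On a shock, the entropy dissipation
at the level $v$ is the height of the normal flux above a chord. This height
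is nonnegative, so its mean over one period of a ripple controls the size of
the spatial normal. We get an upper bound for the gradient which is
\emph{linear} in the dissipation, and which therefore passes without loss
from one spatial scale to the next. The bound is destroyed when, at a finer
scale, the shock splits in two. However, a doubling of variables shows that
the dissipation almost vanishes at the new intermediate state. Near such an
interior zero the bound given by a finer ripple is almost an equality. Hence
the bound can be renewed, with errors which are summable over the scales.

\subsection{Content of the paper}

Section~\ref{s:bv} contains the regularizing effect. In Section~\ref{s:ce} we
deduce that, for a generic flux, the trajectories of $f(\rho)$ neither merge
nor branch at positive times, whatever the entropy solution $\rho$.
Section~\ref{s:kk} gives the applications to \eqref{e:kk} and to systems of
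chromatography type. In Section~\ref{s:ex} we adapt Bressan's example and
state two questions that we leave open. The known results that we use are
collected in the Appendix.

\subsection{Main notation and conventions}

We write $N=d+1$, $X=(t,x)\in\R^N$ and $A(v)=(v,F(v))$. A bounded function
$u$ is an \emph{entropy solution} in an open subset of $\R^N$ if
$\divtx A(u)=0$ and
\begin{equation}\label{e:m}
m_v:=-\divtx\big[\one_{\{u>v\}}\big(A(u)-A(v)\big)\big]\geq0
\qquad\text{for every $v$.}
\end{equation}
The entropy solution of the Cauchy problem given by Theorem~\ref{t:kru} is
called the \emph{Kru\v{z}kov solution}. We denote by $Du$ the space-time
derivative and by $D_xu$ the spatial one. Bounded solutions of continuity
equations are identified with their weakly-$*$ continuous representatives in
time, which are defined up to $t=0$. Quotients $V/\rho$ are set equal to zero
where $\rho=0$.

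\section{A $BV$ regularizing effect}\label{s:bv}

Let $\Gamma:\R\to\R^d$ be a smooth $1$-periodic function with zero mean and
linearly independent components, for instance
$\Gamma(s)=(\cos2\pi s,\dots,\cos2\pi ds)$. Fix $0<\alpha\leq1/(100N)$ and set
\begin{equation}\label{e:G}
\Delta_k:=2^{-k^2},\qquad\kappa_k:=\Delta_k^{1+\alpha},\qquad
G(v):=\sum_{k\geq1}\kappa_k\,\Gamma(v/\Delta_k).
\end{equation}
Then $G\in C^{1,\alpha}(\R;\R^d)$, and any nonzero multiple of $G$ has the
same form.

\begin{theorem}\label{t:bv}
Let $F=F_0+G$, where $F_0\in C^{1,\alpha'}_\loc(\R;\R^d)$ for some
$\alpha'>\alpha$. For every $R>0$ there is a constant $C$ such that every
Kru\v{z}kov solution $u$ with $\|u(0,\cdot)\|_\infty\leq R$ belongs to
$BV_\loc(]0,+\infty[\times\R^d)$ and satisfies
\begin{align}
|Du|(B_r(X))&\leq Cr^d&&\text{if }B_{2r}(X)\subset\,]0,+\infty[\times\R^d,
\label{e:bv1}\\
|D_xu(t,\cdot)|(B_K(x))&\leq C\,\frac{(K+t)^d}{t}
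&&\text{for all }t,K>0,\ x\in\R^d.\label{e:bv2}
\end{align}
\end{theorem}

Throughout this section $F$ and $R$ are as in the theorem, and $C$ denotes
constants depending only on $d$, $\alpha$, $\Gamma$, $F_0$ and $R$.

\subsection{A preliminary lemma on dissipation profiles}

Define
$$
h(\xi):=\max_{s\in\R}\big(-\xi\cdot\Gamma(s)\big),\qquad\xi\in\R^d.
$$
For $\xi\neq0$ the function $\xi\cdot\Gamma$ has zero mean and does not
vanish identically. Hence $|\xi|/C\leq h(\xi)\leq C|\xi|$. For a function $M$
of one variable we put
$$
\langle M\rangle_{k,c}:=\frac1{\kappa_k\Delta_k}
\int_{c-\Delta_k/2}^{c+\Delta_k/2}M(z)\,dz.
$$
The point of the next lemma is that the same number $h(\xi)$ appears in the
lower bound and in the upper bound.

\begin{lemma}\label{l:profile}
There is a constant $C_0$ such that the following holds with
$e_k:=C_02^{-k}$. Let $H\subset[-R,R]$ be an interval and let
$M:H\to[0,+\infty[$ be Lipschitz. Assume that $M'=A'\cdot Z$ and
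$|Z-(\tau,\xi)|\leq\eps$ a.e.~in $H$, for some $Z:H\to\R^N$ and
$(\tau,\xi)\in\R\times\R^d$.
\begin{enumerate}
\item[(i)] If $[c-\Delta_k,c+\Delta_k]\subset H$, then
$$
(1-e_k)h(\xi)\leq\langle M\rangle_{k,c}+C\eps\Delta_k^{-\alpha}.
$$
\item[(ii)] If $[w-6\Delta_k,w+6\Delta_k]\subset H$ and
$|c-w|\leq5\Delta_k$, then
$$
\langle M\rangle_{k,c}\leq(1+e_k)h(\xi)+C\eps\Delta_k^{-\alpha}
+2M(w)/\kappa_k.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\subset H$ be the interval appearing in (i) or in (ii). On $J$ the
function $F_0$ is affine up to an error $C\Delta_k^{1+\alpha'}$. The sum of
the first $k-1$ terms in \eqref{e:G} is affine up to an error
$$
C\Delta_k^2\Delta_{k-1}^{\alpha-1}=C\kappa_k2^{-(2k-1)(1-\alpha)},
$$
and the sum of the terms of index larger than $k$ is bounded by
$C\kappa_{k+1}$. All these quantities are at most $C2^{-k}\kappa_k$.
Moreover $M-(\tau,\xi)\cdot A$ is constant on $J$ up to $C\eps\Delta_k$.
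Thus there is an affine function $\ell$ such that, for $z\in J$,
\begin{equation}\label{e:expand}
\Big|\frac{M(z)}{\kappa_k}-\ell(z)-\xi\cdot\Gamma(z/\Delta_k)\Big|
\leq\delta:=C2^{-k}h(\xi)+C\eps\Delta_k^{-\alpha}.
\end{equation}
As $\Gamma$ has zero mean, $|\langle M\rangle_{k,c}-\ell(c)|\leq\delta$.

Suppose that $[z-\Delta_k,z+\Delta_k]\subset J$. Each half of this interval
contains a point at which $\xi\cdot\Gamma(\cdot/\Delta_k)=-h(\xi)$. Since
$M\geq0$, at both points $\ell\geq h(\xi)-\delta$. Hence
$\ell(z)\geq h(\xi)-\delta$, and the choice $z=c$ gives (i).

In case (ii), we have just seen that the affine function
$g:=\ell-h(\xi)+\delta$ is nonnegative on $[w-5\Delta_k,w+5\Delta_k]$. So
$g(c)\leq2g(w)$, while $g(w)\leq M(w)/\kappa_k+2\delta$ by \eqref{e:expand}.
Therefore
$\langle M\rangle_{k,c}\leq h(\xi)+g(c)\leq h(\xi)+4\delta+2M(w)/\kappa_k$.
\end{proof}

We fix $k_0$ with $e_{k_0}\leq1/2$ and, for $k\geq k_0$, we set
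$$
\Pi_k:=\frac1{1-e_k}\prod_{j>k}\frac{1+e_j}{1-e_j}.
$$
These numbers are bounded, and
\begin{equation}\label{e:Pi}
1\leq\Pi_l(1+e_l)\leq\Pi_k(1-e_k)\qquad\text{for }l>k\geq k_0.
\end{equation}

\subsection{Estimates at a fixed scale}

Theorem~\ref{t:bv} will follow from an a priori estimate.

\begin{propos}\label{p:main}
For every $\eps>0$ there is $C_\eps$ such that every entropy solution
$u\in BV(B_2)$ with $|u|\leq R$ satisfies
$$
|Du|(B_1)\leq C_\eps+\eps|Du|(B_2).
$$
\end{propos}

Let $u$ be as in the proposition, and put $T:=|Du|(B_2)$. We define
$$
\mu:=\frac1{8N},\quad\gamma:=\frac1{100N^2},\quad r_n:=2^{-(1+\gamma)^n},
\quad\Lambda_n:=2^{1+2\sqrt{3\log_2(1/r_n)}}.
$$
Then $r_{n+1}=r_n^{1+\gamma}$. Since
$\gamma(N+1)+3\alpha(1+\gamma)\leq\mu$, we have
\begin{equation}\label{e:loss}
r_{n+1}^{-1-3\alpha}\,r_n^{-\gamma N}\leq r_n^{-1-\mu}.
\end{equation}
Both $\Lambda_n$ and $2^n$ grow more slowly than any negative power of $r_n$.
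We can therefore fix $n_0$, independent of $u$, such that for $n\geq n_0$
\begin{equation}\label{e:n0}
\begin{gathered}
r_n\leq\tfrac1{100},\qquad r_{n+1}\leq\tfrac14r_n,\qquad
2Rr_n^{1/8}\leq\Delta_{k_0},\\
6\Lambda_nr_n^{1/8}\leq1,\qquad
18\Lambda_{n+1}(r_{n+1}/r_n)^{1/8}\leq2^{-n-1}.
\end{gathered}
\end{equation}
From now on $n\geq n_0$.

Let $\omega_r$ be standard nonnegative mollifiers in $\R^N$, supported in
$B_r$, and let $\varphi_n:=\omega_{r_n}*\omega_{r_{n+1}}*\cdots$. This is a
smooth probability density supported in $B_{2r_n}$, with
$\varphi_n\leq Cr_n^{-N}$ and $|\nabla\varphi_n|\leq Cr_n^{-N-1}$. For
$X\in B_{3/2}$ and $v\in[-R,R]$ we set
$$
M_n(X,v):=\varphi_n*m_v(X),\qquad
Z_n(X,v):=\nabla\varphi_n*\one_{\{u>v\}}(X),
$$
and we call $Z_n^x\in\R^d$ the spatial part of $Z_n$. By \eqref{e:m}, $M_n$
is continuous, Lipschitz in $v$, and
\begin{equation}\label{e:M}
0\leq M_n\leq\frac C{r_n},\qquad\partial_vM_n=A'(v)\cdot Z_n,\qquad
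M_n=\omega_{r_n}*M_{n+1}.
\end{equation}
The middle identity is the mollified kinetic equation of \cite{LPT}.

Let $\nu_n(X,\cdot)$ be the image under $u$ of the normalized Lebesgue
measure on $B_{2r_n}(X)$, and let
$$
\beta_n(X,v):=\min\big\{\nu_n(X,]-\infty,v]),\ \nu_n(X,]v,+\infty[)\big\}.
$$
Since $\nabla\varphi_n$ has zero integral, for $z\geq v$ we have
\begin{equation}\label{e:Z}
|Z_n(X,v)|\leq\frac C{r_n}\beta_n(X,v),\qquad
|Z_n(X,z)-Z_n(X,v)|\leq\frac C{r_n}\nu_n(X,]v,z]).
\end{equation}
Finally, we put $\Omega_n:=B_{1+2r_n}$, $Q_n:=\Omega_n\times[-R,R]$ and
\begin{gather*}
\G_n:=\Big\{(X,v)\in Q_n:\ \beta_n(X,v)\geq r_n^{1/4},\ \
\nu_n(X,]v,v+r_n^2])\leq\tfrac12r_n^{1/2}\Big\},\\
E_n(X,v):=2r_n^{-3/4}\int_{\{z>v+r_n^2\}}
\frac{M_n(X,z)}{(z-v)^{1+\alpha}}\,\nu_n(X,dz).
\end{gather*}

\begin{lemma}\label{l:fixed}
We have
$$
\Leb^{N+1}(\G_n)\leq Cr_n^{3/4}T,\qquad
\int_{Q_n\setminus\G_n}\beta_n\leq Cr_n^{1+2\mu}(1+T),\qquad
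\int_{Q_n}E_n\leq Cr_n^\mu T.
$$
\end{lemma}

\begin{proof}
We write $r=r_n$.

{\sc Step 1.} By the relative isoperimetric inequality,
$$
\beta_n(X,v)^{1-1/N}\leq Cr^{1-N}|D\one_{\{u>v\}}|(B_{2r}(X)).
$$
The coarea formula then gives $\int_{Q_n}\beta_n^{1-1/N}\leq CrT$, and the
first estimate follows. Where $\beta_n<r^{1/4}$ we have
$\beta_n\leq r^{2\mu}\beta_n^{1-1/N}$. Moreover
$\int\nu_n(X,]v,v+r^2])\,dv\leq r^2$, so for each $X$ the second condition
defining $\G_n$ fails on a set of levels of measure at most $2r^{3/2}$. This
proves the second estimate.

{\sc Step 2.} We show that there is little dissipation at the values which
$u$ takes nearby:
\begin{equation}\label{e:K}
\int_{\Omega_n}\int M_n(X,z)\,\nu_n(X,dz)\,dX\leq CrT.
\end{equation}
We double the variables as in \cite{Kru}, but we keep the dissipation term.
Take nonnegative $\zeta\in C_c^\infty(B_{3/2})$ and $\psi\in C^\infty_c(B_5)$,
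equal to $1$ on $B_{5/4}$ and on $B_4$ respectively, and set
$\Psi(Y,Y'):=\zeta(Y)r^{-N}\psi((Y-Y')/r)$. Integrating first in $X$, we see
that the left hand side of \eqref{e:K} is at most
$$
C\int\Big(\int\Psi(Y,Y')\,m_{u(Y')}(dY)\Big)dY'.
$$
The function $P(a,b):={\rm sign}(a-b)(A(a)-A(b))$ is symmetric, and
$\divtx P(u,v)=-2m_v$. Hence, writing $P$ for $P(u(Y),u(Y'))$, the last double
integral equals $\frac12\iint P\cdot\nabla_Y\Psi$. For the same reason
$\iint P\cdot\nabla_{Y'}\Psi\geq0$. Now \eqref{e:K} follows from
$$
\iint P\cdot(\nabla_Y+\nabla_{Y'})\Psi
\leq\frac C{r^N}\int_{B_{3/2}}\int_{B_{5r}(Y)}|u(Y)-u(Y')|\,dY'dY\leq CrT.
$$

{\sc Step 3.} Integrating $E_n$ in $v$ and using \eqref{e:K}, we obtain
$\int_{Q_n}E_n\leq Cr^{-3/4-2\alpha}\,rT\leq Cr^\mu T$.
\end{proof}

\subsection{An almost monotone quantity}

We shall estimate $Z_n^x(X,v)$ by averaging $M_n$ over one period of a
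ripple. The period need not be close to $v$, provided that $u$ rarely takes
values in between.

\begin{definition}\label{d:adm}
Let $(X,v)\in\G_n$ and $\lambda_n:=1+2^{-n}$. A pair $(k,c)$, with
$k\geq k_0$ and $c\in\mathbb Q$, is \emph{$n$-admissible at $(X,v)$} if
\begin{enumerate}
\item[(a)] $v+\Delta_k\leq c\leq R-2\Delta_k$;
\item[(b)] $\Delta_k\geq r_n^3$ and $\Delta_k\geq r_n^{1/8}(c-v)$;
\item[(c)] $\nu_n(X,]v,c+\lambda_n\Delta_k])\leq r_n^{1/2}$.
\end{enumerate}
We set $\Phi_n:=0$ outside $\G_n$ and, on $\G_n$,
$$
\Phi_n(X,v):=\inf\big\{\Pi_k\langle M_n(X,\cdot)\rangle_{k,c}:\
(k,c)\text{ is $n$-admissible at }(X,v)\big\}.
$$
\end{definition}

There are countably many pairs, so $\Phi_n$ is a Borel function. The next
lemma produces an admissible pair close to an approximate zero of $M_n$.

\begin{lemma}\label{l:zero}
For every $(X,v)\in\G_n$ there are a level $w\in\,]v,R]$ and an
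$n$-admissible pair $(l,c')$ such that:
\begin{enumerate}
\item[(i)] $\nu_n(X,]v,w[)\leq r_n^{1/2}$, and $w\leq z$ whenever
$\nu_n(X,]v,z])\geq r_n^{1/2}$;
\item[(ii)] $\Delta_l\leq\Lambda_nr_n^{1/8}(w-v)\leq(w-v)/6$ and
$w-4\Delta_l\leq c'\leq w-3\Delta_l$;
\item[(iii)] $M_n(X,w)/\kappa_l\leq E_n(X,v)$.
\end{enumerate}
Moreover, on $\G_n$ we have
\begin{gather}
\Phi_n\leq Cr_n^{-5},\qquad
\Phi_n\leq C\big(r_n^{-1-3\alpha}\beta_n+E_n\big),\label{e:upper}\\
h(Z_n^x)\leq\Phi_n+Cr_n^{-1/2-3\alpha}.\label{e:lower}
\end{gather}
\end{lemma}

\begin{proof}
We omit $X$ and write $r=r_n$. Since $\beta_n(v)\geq r^{1/2}$, there is a
smallest $q\leq R$ with $\nu_n(]v,q])\geq r^{1/2}$. By the definition of
$\G_n$ we have $\nu_n(]v+r^2,q])\geq\frac12r^{1/2}$. Hence some
$w\in\,]v+r^2,q]$ satisfies
\begin{equation}\label{e:w}
\frac{M_n(w)}{(w-v)^{1+\alpha}}\leq r^{1/4}E_n(v).
\end{equation}
Property (i) holds because $w\leq q$.

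Let $l$ be the largest index with $\Delta_l\geq r^{1/8}(w-v)$. By
\eqref{e:n0} it exists and $l\geq k_0$. Since $\Delta_l\geq r^3$, we have
$l^2\leq3\log_2(1/r)$ and so $\Delta_l/\Delta_{l+1}=2^{2l+1}\leq\Lambda_n$.
Together with \eqref{e:n0}, this gives the bounds on $\Delta_l$ in (ii).
Any rational $c'\in[w-4\Delta_l,w-3\Delta_l]$ then yields an admissible pair,
because $c'-\Delta_l\geq v$ and $c'+2\Delta_l<w$. Property (iii) follows from
\eqref{e:w} and $\kappa_l\geq r^{1/4}(w-v)^{1+\alpha}$.

The first bound in \eqref{e:upper} is a consequence of $M_n\leq C/r$ and
$\kappa_l\geq r^4$. By (i) and \eqref{e:Z}, $|Z_n|\leq C\beta_n(v)/r$ on
$[v,w[$. Thus $M_n\leq M_n(w)+C\Delta_l\beta_n(v)/r$ on $[w-5\Delta_l,w]$,
which gives the second bound.

To prove \eqref{e:lower}, take any admissible pair $(k,c)$ and apply
Lemma~\ref{l:profile}(i) with $H=[v,c+\lambda_n\Delta_k]$ and
$(\tau,\xi)=Z_n(v)$. By (c) and \eqref{e:Z} we can take $\eps=Cr^{-1/2}$. It
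remains to use $\Delta_k\geq r^3$ and \eqref{e:Pi}.
\end{proof}

The following lemma is the core of the proof. It is essential that the
coefficient of the first term on the right is exactly $1$.

\begin{lemma}\label{l:mono}
For every $n\geq n_0$,
$$
\int_{Q_{n+1}}\Phi_{n+1}\leq\int_{Q_n}\Phi_n+Cr_n^\mu(1+T).
$$
\end{lemma}

\begin{proof}
Let $(X,v)\in Q_n$ and $X'\in\Omega_{n+1}$ with $|X-X'|<r_n$. Then
$B_{2r_{n+1}}(X')\subset B_{2r_n}(X)$, so that
\begin{equation}\label{e:nu}
\nu_{n+1}(X',\cdot)\leq r_n^{-\gamma N}\nu_n(X,\cdot).
\end{equation}

{\sc Step 1.} By \eqref{e:upper}, \eqref{e:nu} and \eqref{e:loss} we always
have
\begin{equation}\label{e:birth}
\Phi_{n+1}(X',v)\leq Cr_n^{-1-\mu}\beta_n(X,v)+CE_{n+1}(X',v).
\end{equation}
We shall use this when $(X,v)\notin\G_n$.

{\sc Step 2.} Assume that $(X,v)\in\G_n$, let $(k,c)$ be $n$-admissible at
$(X,v)$, and put $M:=M_{n+1}(X',\cdot)$. We claim that
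\begin{equation}\label{e:renew}
\Phi_{n+1}(X',v)\leq\Pi_k\langle M\rangle_{k,c}+Cr_n^{-1/2-\mu}
+CE_{n+1}(X',v).
\end{equation}
This is clear if $(X',v)\notin\G_{n+1}$, or if $(k,c)$ is $(n+1)$-admissible
at $(X',v)$. Conditions (a) and (b) persist from $n$ to $n+1$. In the
remaining case, therefore, $(X',v)\in\G_{n+1}$ and
$$
\nu_{n+1}(X',]v,c+\lambda_{n+1}\Delta_k])>r_{n+1}^{1/2}.
$$
Let $w$ and $(l,c')$ be given by Lemma~\ref{l:zero} at $(X',v)$, with index
$n+1$. By (i) of that lemma, $w\leq c+\lambda_{n+1}\Delta_k$, and then
$w-v\leq3r_n^{-1/8}\Delta_k$ by (b). Using (ii) and \eqref{e:n0}, we get
$$
6\Delta_l\leq18\Lambda_{n+1}(r_{n+1}/r_n)^{1/8}\Delta_k
\leq(\lambda_n-\lambda_{n+1})\Delta_k.
$$
In particular $l>k$. Since also $6\Delta_l\leq w-v$, we conclude that
$$
[w-6\Delta_l,w+6\Delta_l]\subset H:=[v,c+\lambda_n\Delta_k].
$$
By (c), \eqref{e:nu} and \eqref{e:Z}, on $H$ the function
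$Z_{n+1}(X',\cdot)$ differs from $(\tau,\xi):=Z_{n+1}(X',v)$ by at most
$\eps:=Cr_{n+1}^{-1}r_n^{1/2-\gamma N}$. Since
$\Delta_k\geq\Delta_l\geq r_{n+1}^3$, estimate \eqref{e:loss} gives
$\eps\Delta_k^{-\alpha}\leq\eps\Delta_l^{-\alpha}\leq Cr_n^{-1/2-\mu}$.

We apply Lemma~\ref{l:profile}(ii) to $(l,c')$, then \eqref{e:Pi}, and then
Lemma~\ref{l:profile}(i) to $(k,c)$. With
$\mathcal E:=r_n^{-1/2-\mu}+E_{n+1}(X',v)$, this yields
\begin{align*}
\Pi_l\langle M\rangle_{l,c'}&\leq\Pi_l(1+e_l)h(\xi)+C\mathcal E\\
&\leq\Pi_k(1-e_k)h(\xi)+C\mathcal E
\leq\Pi_k\langle M\rangle_{k,c}+C\mathcal E,
\end{align*}
and \eqref{e:renew} is proved.

{\sc Step 3.} We multiply \eqref{e:renew} by $\omega_{r_n}(X-X')$ and
integrate over $X'\in\Omega_{n+1}$. By \eqref{e:M}, the first term on the
right contributes at most $\Pi_k\langle M_n(X,\cdot)\rangle_{k,c}$. Taking
the infimum over $(k,c)$, we can replace this by $\Phi_n(X,v)$. If
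$(X,v)\notin\G_n$, we integrate \eqref{e:birth} in the same way.

Finally we integrate over $(X,v)\in Q_n$. Since
$\Omega_{n+1}+B_{r_n}\subset\Omega_n$, we obtain
\begin{align*}
\int_{Q_{n+1}}\Phi_{n+1}\leq\int_{Q_n}\Phi_n
&+Cr_n^{-1/2-\mu}\Leb^{N+1}(\G_n)\\
&+Cr_n^{-1-\mu}\int_{Q_n\setminus\G_n}\beta_n+C\int_{Q_{n+1}}E_{n+1},
\end{align*}
and we conclude by Lemma~\ref{l:fixed}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p:main}]
We have $\nabla_x(\varphi_n*u)=\int_{-R}^RZ_n^x\,dv$. We use \eqref{e:lower}
on $\G_n$ and \eqref{e:Z} on its complement. By Lemma~\ref{l:fixed},
$$
\int_{B_1}|\nabla_x(\varphi_n*u)|\leq C\int_{Q_n}\Phi_n+Cr_n^\mu(1+T).
$$
We iterate Lemma~\ref{l:mono} from an index $n_1\geq n_0$, at which we use
the first bound in \eqref{e:upper}, and we let $n\to\infty$. Since
$|\partial_tu|=|\div F(u)|\leq C|D_xu|$ as measures, we get
$$
|Du|(B_1)\leq Cr_{n_1}^{-5}+C(1+T)\sum_{n\geq n_1}r_n^\mu.
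$$
It suffices to choose $n_1$ large, depending on $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bv}]
{\sc Step 1.} We remove the last term in Proposition~\ref{p:main} by a
standard absorption argument. For $u$ as in the proposition, let
$$
S:=\sup\big\{|Du|(B_r(X)):\ B_{2r}(X)\subset B_2\big\}<+\infty.
$$
Each of these balls $B_r(X)$ is covered by $C_N$ balls $B_{r/4}(Y)$ with
$Y\in B_r(X)$, and $|Du|(B_{r/2}(Y))\leq S$. The equation is invariant under
translations and dilations of space-time, and $r\leq1$. Hence the proposition
gives $S\leq C_N(C_\eps+\eps S)$. With $\eps=1/(2C_N)$ we obtain
$|Du|(B_1)\leq S\leq C$.

{\sc Step 2.} If the initial datum is smooth, the Kru\v{z}kov solution is
locally $BV$, and \eqref{e:bv1} follows from Step 1 by scaling. Covering
$[t/2,t]\times B_{K+Lt}(x)$ by balls of radius $t/4$, where $L$ is the
propagation speed, we see that the variation of $u$ in this cylinder is at
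most $C(K+t)^d$. On the other hand, by \eqref{e:contr} applied to translates,
$$
|D_xu(t,\cdot)|(B_K(x))\leq C|D_xu(s,\cdot)|(B_{K+Lt}(x))
\qquad\text{for }s\leq t.
$$
Averaging over $s\in[t/2,t]$ gives \eqref{e:bv2}. For a general datum we
mollify, and we pass to the limit by \eqref{e:contr} and the lower
semicontinuity of the variation.
\end{proof}

\section{Continuity equations driven by entropy solutions}\label{s:ce}

Let $\X$ be the Fr\'echet space of all $F\in C^1([0,+\infty[;\R^d)$ with
$F(0)=0$, endowed with the locally uniform convergence of derivatives. For
$F\in\X$ we set $f(\rho):=F(\rho)/\rho$ and $f(0):=F'(0)$. Then $f$ is
continuous, and the flux $U\mapsto U\otimes f(|U|)$ of \eqref{e:kk} is of
class $C^1$. Let $\X_0\subset\X$ consist of the restrictions to
$[0,+\infty[$ of the fluxes of Theorem~\ref{t:bv} which vanish at $0$. This
set is dense, since it contains $F_0+\eps(G-G(0))$ for all smooth $F_0\in\X$
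and all $\eps\neq0$.

By a \emph{density for $F$} we mean a bounded nonnegative entropy solution
$\rho$ of \eqref{e:scl} in $]0,+\infty[\times\R^d$. We study the equation
\begin{equation}\label{e:ce}
\partial_tV+\div\big(f(\rho)V\big)=0,
\end{equation}
which is solved by $\rho$ itself. By Theorem~\ref{t:sup}, every bounded
solution $V\geq0$ has a \emph{representation}. This is a Radon measure $\eta$,
concentrated on the integral curves $y$ of $f(\rho)$, such that
$(\pi_t)_\#\eta=V(t,\cdot)\Leb^d$ for all $t\geq0$, where $\pi_t(y):=y(t)$.
We identify absolutely continuous measures with their densities. If $g$ is a
bounded Borel function of the curve, $(\pi_t)_\#(g\eta)$ solves \eqref{e:ce}.

\begin{definition}\label{d:flow}
A flux $F\in\X$ has the \emph{flow property} if the following holds for every
density $\rho$ and every representation $\eta$ of $\rho$. For a.e.~pair
$(s,t)$ of positive times there is a Borel map $Y:\R^d\to\R^d$ such that
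$y(s)=Y(y(t))$ for $\eta$-a.e.~$y$.
\end{definition}

Properties of this kind are central in the work of Ambrosio \cite{Amb} and of
Bianchini and Bonicatto \cite{BB}.

\begin{lemma}\label{l:X0}
Every $F\in\X_0$ has the flow property.
\end{lemma}

\begin{proof}
A density $\rho$ coincides with a Kru\v{z}kov solution from almost every
positive time on. By Theorem~\ref{t:bv}, the divergence free field $A(\rho)$
is locally $BV$ in $\{t>0\}$. Fix $s>0$ and $\phi\in C_c(\R^d)$, and define a
bounded function $\theta$ by
$\rho\theta(t,\cdot)=(\pi_t)_\#\big(\phi(y(s))\eta\big)$. Then
$\divtx(A(\rho)\theta)=0$, so $\divtx(A(\rho)\theta^2)=0$ by
Theorem~\ref{t:amb}. On bounded time intervals $\rho\theta$ has bounded
support. Hence $\int\rho\theta^2\,dx$ is essentially constant in time.

The function $\theta(t,y(t))$ is the orthogonal projection in $L^2(\eta)$ of
$\phi(y(s))$ on the space of functions of $y(t)$. Therefore
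\begin{align*}
\int\phi(y(s))^2d\eta-\int\rho\theta^2(t,x)\,dx
&=\int|\phi(y(s))-\theta(t,y(t))|^2d\eta\\
&\leq\int|\phi(y(s))-\phi(y(t))|^2d\eta.
\end{align*}
The last integral tends to $0$ as $t\to s$. So the left hand side vanishes
for a.e.~$t$, that is, $\phi(y(s))$ is a function of $y(t)$. We conclude by
letting $\phi$ vary in a countable family which generates the Borel sets.
\end{proof}

Category arguments for uniqueness go back to Orlicz \cite{Orl} and, for
transport equations, to Lions \cite{Lio}. There the vector field is generic.
Here we treat at once all the vector fields generated by one flux. This is
possible because the set of densities is compact.

\begin{theorem}\label{t:generic}
The fluxes with the flow property form a residual subset of $\X$, which
contains $\X_0$.
\end{theorem}

\begin{proof}
{\sc Step 1.} For an integer $j\geq1$ and a representation $\eta$, set
$$
D_j(\eta):=\int_0^j\!\!\int_0^j\inf_{Y\in C(\R^d;\R^d)}
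\int|y(s)-Y(y(t))|^2\,(j-|y(0)|)^+\,d\eta(y)\,ds\,dt.
$$
Let $D_j(F)$ be the supremum of $D_j(\eta)$ over all representations of all
densities $\rho\leq j$ for $F$. Continuous maps are dense in $L^2$, and the
curves have bounded speed. Hence $F$ has the flow property if and only if
$D_j(F)=0$ for all $j$. We shall prove that
\begin{equation}\label{e:usc}
F_n\to F\text{ in }\X,\quad F\in\X_0\qquad\Longrightarrow\qquad
D_j(F_n)\to0.
\end{equation}
Then, for all $i,j\geq1$, the interior of $\{D_j<1/i\}$ contains the dense
set $\X_0$, and the theorem follows by taking the intersection.

{\sc Step 2.} Let $\rho_n\leq j$ be densities for $F_n$, with dissipation
measures $m^n_v$. These measures are nonnegative and bounded in
$W^{-1,\infty}$. By Murat's lemma \cite{Mur} they are precompact in
$H^{-1}_\loc$. Since $F_n\to F$ locally uniformly, the distributions
$\divtx[\one_{\{\rho_n>v\}}(A(\rho_n)-A(v))]$ are precompact in
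$H^{-1}_\loc$ too.

If $(\tau,\xi)\cdot A$ is constant on an interval, Lemma~\ref{l:profile}(i)
with $M=0$, $\eps=0$ and $k$ large gives $\xi=0$, and then $\tau=0$. Thus
Theorem~\ref{t:panov} applies. Along a subsequence, $\rho_n$ converges in
$L^1_\loc$ to a density $\rho$ for $F$, and $b_n:=f_n(\rho_n)$ converges in
$L^1_\loc$ to $b:=f(\rho)$.

{\sc Step 3.} Let $\eta_n$ be representations of $\rho_n$. They are locally
equibounded measures on a locally compact space of equi-Lipschitz curves.
Along a further subsequence they converge, in duality with compactly
supported continuous functions, to a measure $\eta$. We have
$(\pi_t)_\#\eta=\rho(t,\cdot)$ for a.e.~$t$, and then for all $t$ by
continuity. If $\chi\in C_c(\R^d)$ is nonnegative and $\tilde b$ is a bounded
continuous vector field, then
$$
\int\chi(y(0))\Big|y(t)-y(0)-\int_0^t\tilde b(s,y(s))\,ds\Big|\,d\eta_n
\leq C\|b_n-\tilde b\|_{L^1([0,t]\times B_K)},
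$$
with $C$ and $K$ independent of $n$ and $\tilde b$. We let $n\to\infty$ and
then $\tilde b\to b$, using $\rho\leq j$. This shows that $\eta$ is
concentrated on integral curves of $b$, so it is a representation of $\rho$.

For fixed $(s,t)$, the infimum in the definition of $D_j$ is upper
semicontinuous with respect to $\eta$, being an infimum of continuous
functionals. It is also bounded uniformly in $n$, $s$ and $t$. By Fatou's
lemma and Lemma~\ref{l:X0},
$$
\limsup_{n\to\infty}D_j(\eta_n)\leq D_j(\eta)=0.
$$
As $\rho_n$ and $\eta_n$ were arbitrary, \eqref{e:usc} follows.
\end{proof}

The flow property gives renormalization, with no $BV$ assumption.

\begin{lemma}\label{l:ren}
Let $F$ have the flow property and let $\rho$ be a density. If $V$ solves
\eqref{e:ce} in $]0,+\infty[\times\R^d$ and $|V|\leq\rho$, then $V^2/\rho$
solves \eqref{e:ce} there.
\end{lemma}

\begin{proof}
Let $\eta^\pm$ be representations of $(\rho\pm V)/2$. Then
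$\eta:=\eta^++\eta^-$ is a representation of $\rho$, and
$\eta^+-\eta^-=g\eta$ with $|g|\leq1$. Thus $V(t,\cdot)=(\pi_t)_\#(g\eta)$.
For a.e.~$t$, the point $y(t)$ determines $y(s)$ for a countable dense set of
times $s$, hence the whole curve, up to an $\eta$-negligible set. For such
$t$ we have $g(y)=(V/\rho)(t,y(t))$ $\eta$-a.e., and so
$(V^2/\rho)(t,\cdot)=(\pi_t)_\#(g^2\eta)$.
\end{proof}

\section{Applications to the Keyfitz and Kranzer system and to
chromatography}\label{s:kk}

We adopt the notion of solution of \cite{ABDL,ACFS}. For its relation with the
entropy inequalities of the system, see \cite{ABDL,DL}.

\begin{definition}
A bounded distributional solution $U$ of \eqref{e:kk} is a
\emph{renormalized entropy solution} if $|U|$ coincides a.e.~with the
Kru\v{z}kov solution of \eqref{e:scl} with datum $|\bar U|$.
\end{definition}

\begin{theorem}\label{t:kk}
Let $d\geq1$ and let $F$ have the flow property. In particular, $F$ can be
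any element of a residual subset of $\X$ containing $\X_0$. Then, for every
$p\geq1$:
\begin{enumerate}
\item[(i)] for every $\bar U\in L^\infty(\R^d;\R^p)$, problem \eqref{e:kk}
has a unique renormalized entropy solution $U$;
\item[(ii)] $U\in C^0([0,+\infty[;L^1_\loc(\R^d;\R^p))$;
\item[(iii)] if the data $\bar U_n$ are equibounded and converge to $\bar U$
in $L^1_\loc$, then $U_n(t,\cdot)\to U(t,\cdot)$ in $L^1_\loc$, locally
uniformly in $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\rho$ be the Kru\v{z}kov solution with datum $|\bar U|$, let $\eta$ be a
representation of $\rho$, and put $\bar\theta:=\bar U/|\bar U|$. Let $\K$ be
the set of $\R^p$-valued solutions $U$ of the linear equation \eqref{e:ce}
with $U(0,\cdot)=\bar U$ and $|U|\leq\rho$. This set is convex, and it
contains every renormalized entropy solution. It is not empty, because it
contains $(\pi_t)_\#\big(\bar\theta(y(0))\eta\big)$.

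{\sc Existence and uniqueness.} As in \cite{ACFS}, the initial time is
handled through the continuity of $\rho$. Let $U\in\K$ and
$W:=\rho-|U|^2/\rho$. By Lemma~\ref{l:ren}, $W$ is a nonnegative solution of
\eqref{e:ce}. With $L:=\|f(\rho)\|_\infty$, finite speed of propagation gives
\begin{equation}\label{e:cone}
\int_{B_K}W(t,x)\,dx\leq\int_{B_{K+Lt}}W(s,x)\,dx
\qquad\text{for a.e.~}0<s<t.
\end{equation}
Since $|U|^2/\rho\geq2U\cdot\bar\theta-\rho$, we have
$W\leq2(\rho-U\cdot\bar\theta)$. As $s\to0$, the right hand side of this
inequality converges weakly-$*$ to $2(|\bar U|-\bar U\cdot\bar\theta)=0$.
Hence $W=0$ a.e. Thus every $U\in\K$ satisfies $|U|=\rho$ a.e., and is a
renormalized entropy solution. Applying this to the midpoint of two elements
of $\K$, we see by strict convexity of the ball that they coincide.

{\sc Strong continuity.} Fix $t_0\geq0$ and let
$\theta_0:=U(t_0,\cdot)/\rho(t_0,\cdot)$, so that $|\theta_0|\leq1$. The
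function equal to $U$ for $t\leq t_0$, and to
$(\pi_t)_\#\big(\theta_0(y(t_0))\eta\big)$ for $t\geq t_0$, belongs to $\K$.
Its modulus is therefore $\rho$ a.e., which forces $|\theta_0(y(t_0))|=1$ for
$\eta$-a.e.~$y$. So $|U(t_0,\cdot)|=\rho(t_0,\cdot)$ for \emph{every} $t_0$.
Now $U$ is weakly continuous and $|U|$ is strongly continuous in $L^2_\loc$,
which gives (ii).

{\sc Stability.} By \eqref{e:contr}, $\rho_n:=|U_n|$ converges to $\rho$ in
$L^1_\loc$, locally uniformly in time. The functions $U_n$ are weakly-$*$
equicontinuous in time, and each of their limit points belongs to
$\K=\{U\}$. Hence, if $t_n\to t$, then $U_n(t_n,\cdot)$ converges weakly-$*$
to $U(t,\cdot)$, while the moduli converge strongly. So the convergence is
strong, and (iii) follows.
\end{proof}

The chromatography system studied in \cite{ACFS} has the form
\begin{equation}\label{e:chrom}
\partial_tu_i+\div\big(f(u_1+\dots+u_p)\,u_i\big)=0,\qquad i=1,\dots,p,
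\end{equation}
with $d=1$ and $f(\rho)=1/(1+\rho)$. For a generic $f$ we can treat any
dimension, without regularity or lower bounds on the total concentration.

\begin{corol}
Let $F$ have the flow property, and let $\bar u_1,\dots,\bar u_p$ be bounded
and nonnegative. Then \eqref{e:chrom} has a unique nonnegative solution in
$C^0([0,+\infty[;L^1_\loc)$ with these data such that $\rho=\sum_iu_i$ is a
Kru\v{z}kov solution of \eqref{e:scl}.
\end{corol}

\begin{proof}
Let $\bar\rho:=\sum_i\bar u_i$, and let $U$ solve \eqref{e:kk} with
$\bar U_i=(\bar\rho\bar u_i)^{1/2}$. By Lemma~\ref{l:ren} and
Theorem~\ref{t:kk}, $u_i:=U_i^2/|U|$ is a solution with the required
properties. Two solutions have the same sum $\rho$. If $V$ is a component of
their difference, then $W:=V^2/\rho\leq|V|$ satisfies \eqref{e:cone}. Letting
$s\to0$ we get $V=0$.
\end{proof}

\section{An example of nonexistence}\label{s:ex}

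In Theorem~\ref{t:kk} the word ``residual'' cannot be replaced by ``open and
dense''. To show this we insert the mechanism of Bressan's example
\cite{Bre}, an infinite sequence of shears carried by contact
discontinuities, into a short interval of values of an arbitrary flux.
Compare also Depauw \cite{Dep}.

\begin{propos}\label{p:bad}
Let $d,p\geq2$. There is a dense subset of $\X$, made of smooth fluxes, for
each of which some bounded datum has no global renormalized entropy solution.
\end{propos}

\begin{proof}
{\sc Step 1. The flux.} Take a smooth flux, and choose $a_1,a_2$ close to
$F'(1)$ so that $F(1)$, $a_1$, $a_2$ are not collinear. A small modification
of $F'$ in a very short neighbourhood of $1$ preserves this condition and
achieves the following. On an interval $I\ni1$, $F'$ takes values in the
segment $[a_1,a_2]$, and $F'=a_j$ on a subinterval $I_j=[v_j,v_j+\delta]$ for
$j=1,2$.

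Choose linear coordinates $(s,y_1,y_2,z)\in\R^3\times\R^{d-2}$ on space-time
whose first three basis vectors are $A(1)$, $(1,a_1)$ and $(1,a_2)$. In these
coordinates $A=(1,A_1,A_2,0)$ on $I$. Writing $j':=3-j$, on $I_j$ we have
$A_j(v)=v+{\rm const}$, while $A_{j'}$ equals a constant $c_j$.

{\sc Step 2. The modulus.} To each $n\geq1$ we associate $j=1$ if $n$ is odd
and $j=2$ if $n$ is even. Starting from $s_1=0$ and $q^1=(1,0)$, define
$$
s_{n+1}:=s_n+\frac1{\delta|q^n_j|},\qquad q^{n+1}_j:=q^n_j,\qquad
q^{n+1}_{j'}:=q^n_{j'}-{\rm sign}(q^n_j)K_n,
$$
where the integer $K_n\geq1$ is so large that $|q^{n+1}_{j'}|\geq2^n$. Then
$s_n\uparrow s_\infty<+\infty$. Denoting by $\{\cdot\}$ the fractional part,
we set
$$
\rho:=v_j+\delta\big\{K_n\big(y_{j'}-c_j(s-s_n)\big)\big\}
\qquad\text{for }s_n<s<s_{n+1},
$$
and $\rho:=1$ for $s\notin[0,s_\infty]$.

For every $v$, the field $\one_{\{\rho>v\}}(A(\rho)-A(v))$ has constant $s$
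and $z$ components. In the $n$-th slab its $y_{j'}$ component is constant and
its $y_j$ component does not depend on $y_j$. So it is divergence free, and
the same holds for $A(\rho)$. The discontinuities of $\rho$ lie on countably
many hyperplanes transversal to the time slices, so $\rho$ is continuous in
time with values in $L^1_\loc$. Thus $\rho$ is a Kru\v{z}kov solution for
$t\geq0$.

{\sc Step 3. Mixing.} We identify a coordinate plane of $\R^p$ with
$\mathbb C$, and we let $\bar U$ be the restriction of $\rho e^{2\pi iy_1}$
to $\{t=0\}$. Suppose that $U=\rho\theta$ is a renormalized entropy solution.
Then $|\theta|=1$ and, in $\{t>0\}$,
$$
\partial_s\theta+\partial_{y_1}(A_1(\rho)\theta)
+\partial_{y_2}(A_2(\rho)\theta)=0.
$$
We regard $s$ as the time variable. For $s<s_\infty$ the field is locally
$BV$ and divergence free, so $\theta$ is transported by its flow \cite{Amb}.
In particular $\theta=e^{2\pi iy_1}$ for $s<0$. Up to a translation, the flow
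across the $n$-th slab is the shear
$y_j\mapsto y_j+\{K_ny_{j'}\}/|q^n_j|$. It transforms $e^{2\pi iq^n\cdot y}$
into a constant multiple of $e^{2\pi iq^{n+1}\cdot y}$.

Let $O$ be a ball in the variables $(y,z)$ on which $t$ is so large that all
backward trajectories from $[0,s_\infty]\times O$ reach $\{s=0\}$ inside
$\{t>0\}$. On $O$ the functions $\theta(s_n,\cdot)$ are plane waves whose
frequencies diverge. By weak continuity $\theta(s_\infty,\cdot)=0$ on $O$.
Hence $\theta=0$ on $]s_\infty,+\infty[\times O$, a contradiction.
\end{proof}

Theorem~\ref{t:kk} does not decide the case of any given smooth flux, and our
proof of Theorem~\ref{t:bv} needs $\alpha$ to be small. We leave two problems
open.

\begin{question}
Does Theorem~\ref{t:bv} hold for every $\alpha<1$? By \cite{GJ}, this would
make two derivatives the exact threshold for the regularizing effect when
$d\geq2$.
\end{question}

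\begin{question}
Let $d=2$, and let $f$ be a smooth curve with nonvanishing curvature. Is
\eqref{e:kk} well-posed for all bounded data?
\end{question}

\appendix

\section{Known results used in the paper}

\begin{theorem}[Kru\v{z}kov \cite{Kru}]\label{t:kru}
Let $F\in C^1(\R;\R^d)$ and $\bar u\in L^\infty(\R^d)$. There is a unique
bounded entropy solution $u\in C^0([0,+\infty[;L^1_\loc(\R^d))$ with
$u(0,\cdot)=\bar u$. It takes values between the essential infimum and
supremum of $\bar u$. If $u_1,u_2$ are two such solutions and $L$ bounds
$|F'|$ on an interval containing their ranges, then for $s\leq t$
\begin{equation}\label{e:contr}
\int_{B_K(x)}|u_1-u_2|(t,\cdot)\leq\int_{B_{K+L(t-s)}(x)}|u_1-u_2|(s,\cdot).
\end{equation}
\end{theorem}

In particular, locally $BV$ data give solutions which are locally $BV$ in
space-time. The proof of \eqref{e:contr} applies to any two bounded entropy
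solutions in $\{t>0\}$, when $s$ and $t$ are Lebesgue points in time. Hence
any such solution agrees, for a.e.~$s>0$, with the Kru\v{z}kov solution
starting from its value at time $s$.

\begin{theorem}[Ambrosio \cite{Amb}]\label{t:amb}
Let $\Omega\subset\R^N$ be open and let $B\in BV_\loc(\Omega;\R^N)$ be
divergence free. If $\theta\in L^\infty(\Omega)$ and $\div(B\theta)=0$, then
$\div(B\theta^2)=0$.
\end{theorem}

This is the stationary case of the renormalization theorem, which is used in
the same way in \cite{ADL} and in \cite[Lemma 2.1]{ACFS}.

\begin{theorem}[Superposition principle, {\cite[Theorem 8.2.1]{AGS}}]
\label{t:sup}
Let $b$ be a Borel vector field with $|b|\leq L$, and let $V\geq0$ be a
bounded solution of $\partial_tV+\div(bV)=0$ in $]0,+\infty[\times\R^d$. Then
there is a Radon measure $\eta$ on the space of $L$-Lipschitz curves
$y:[0,+\infty[\to\R^d$, concentrated on integral curves of $b$, such that
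$(\pi_t)_\#\eta=V(t,\cdot)\Leb^d$ for all $t\geq0$.
\end{theorem}

The statement in \cite{AGS} concerns finite measures, but its proof covers
the present case. One convolves $V$ and $bV$ with a Gaussian, and lifts the
smoothed initial density to the space of curves through the flow of the
quotient, whose modulus is at most $L$. With the locally uniform topology,
the set of $L$-Lipschitz curves starting from a closed ball is compact. The
lifted measures are therefore locally equibounded, and one passes to the
limit as in Step 3 of the proof of Theorem~\ref{t:generic}.

\begin{theorem}[Panov \cite{Pan2}]\label{t:panov}
Let $A:\R\to\R^N$ be continuous, and assume that for every $\zeta\neq0$ the
function $\zeta\cdot A$ is not constant on any nontrivial interval. Let
$(u_n)$ be bounded in $L^\infty(\Omega)$, with $\Omega\subset\R^N$ open. If
for every $v$ the sequence $\div[\one_{\{u_n>v\}}(A(u_n)-A(v))]$ is
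precompact in $H^{-1}_\loc(\Omega)$, then $(u_n)$ is precompact in
$L^1_\loc(\Omega)$.
\end{theorem}

\end{document}
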